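# Exact asymptotics and the measure of maximal entropy for square-free and power-free words

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the number of ternary square-free words of length $n$ is $C\alpha^n+O(\vartheta^n)$ with $\vartheta<\alpha$, and that the number of circularly square-free ones is $\alpha^n+O(\vartheta^n)$. The ternary square-free shift has a unique measure of maximal entropy, and this measure is Bernoulli. The same holds for every exponentially growing power-free language of exponent at least 2. For all exponents we prove meromorphic continuation of the generating function and finiteness of the set of ergodic measures of maximal entropy. No proof uses a computer.

## 1. Introduction

Fix an alphabet of size $d\ge2$ and an exponent $\beta>1$, possibly marked with a $+$. For $p\geq1$, let $e(p)$ be the least integer with $(p+e(p))/p\ge\beta$; for a marked exponent the inequality is strict. A *forbidden word* is a word of period $p$ and length $p+e(p)$. For $\beta=2$ these are the squares.

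Let $L$ be the set of words with no forbidden factor, and $L_n$ the set of those of length $n$. We also write $x\in L$ for infinite words with no forbidden factor. Put
$$c_n=\#L_n,\qquad \alpha=\lim c_n^{1/n}.$$
Submultiplicativity gives $c_n\ge\alpha^n$. Let $c_n^\circ$ count the *circular* words of length $n$, meaning the words all of whose rotations lie in $L$. The bi-infinite words in $L$ form a subshift $X$ of entropy $\log\alpha$. We abbreviate "measure of maximal entropy" to MME.

**We assume throughout that $\alpha>1$.** For $\beta\ge2$, this holds exactly when $d\ge3$, or $d=2$ and $\beta\ge(7/3)^+$ [Br, KS].

### Previous results

*Counting.* For ternary square-free words, $1.3017597<\alpha<1.3017619$ [S2]. Numerical work of Noonan–Zeilberger [NZ] and Richard–Grimm [RG] predicts $c_n\sim C\alpha^n$, and [RG] estimates $C\approx12.72$. Bui and Rosenfeld [BR] proved $c_n=\Theta(\alpha^n)$ under a smallness condition, which for squares covers $d\ge5$. To my knowledge even this bound was open for $d=3$.

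*Circular words.* Shur [S1] asked whether circular and ordinary ternary square-free words have the same growth rate. Equality is proved for $d\ge5$ in [BR], where $d=3,4$ are left open.

*Measures.* Pavlov's theorem [P] gives a unique MME with the K-property when $\beta>3$ and $d$ is large (see [C]). Climenhaga [C] proved uniqueness for $\beta>12$. He asked whether uniqueness holds whenever $\alpha>1$, and whether the MME is Bernoulli when $\beta>12$.

*Transitions.* Restivo and Salemi [RS] asked when two ternary square-free words can be joined by a third. The property that every right-extendable word can be joined to every left-extendable word was proved for cube-free words by Petrova and Shur [PS]. Rukavicka [Ru] proved it for $d\ge3$ and rational $\beta\ge2$, except for ternary square-free words.

### New results

**Theorem A.** For all $d,\beta$ with $\alpha>1$:

1. The series $\sum c_nz^n$ continues meromorphically to a disc of radius greater than $1/\alpha$. For some integer $k\ge0$ we have $c_n\asymp(n+1)^k\alpha^n$.
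2. The number $R=\limsup c_n^\circ/\alpha^n$ is a positive integer.
3. The subshift $X$ has at most $R$ ergodic MMEs.
4. If $\beta$ is rational, then $\alpha$ is a computable real number.

**Theorem B.** Suppose that $\beta\ge2$, or that
$$S:=\sum_{p\ge1}(p+e(p))(2/d)^{e(p)}<\tfrac12. \tag{1}$$
Then there are $C_0\ge1$ and $\vartheta<\alpha$ such that
$$c_n=C_0\alpha^n+O(\vartheta^n),\qquad c_n^\circ=\alpha^n+O(\vartheta^n).$$
Moreover $X$ has a unique MME, and it is isomorphic to a Bernoulli shift.

For each $\beta>1$, condition (1) holds for all large $d$.

**Theorem C.** Let $\beta\ge2$. Suppose $u$ is a prefix of a right-infinite word in $L$, and $v$ is a suffix of a left-infinite word in $L$. Then for every sufficiently large $n$ there is a word $w$ of length $n$ with $uwv\in L$.

Climenhaga's uniqueness question remains open when $\beta<2$ and (1) fails. There we obtain only Theorem A.

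### Method

The guiding idea is that of Climenhaga, Fisher and Thompson [CFT], which builds on [CT]. One works at a fixed coarse scale, splits each orbit segment into a good core that can be glued and a bad remainder, and proves that the bad part has smaller entropy.

We use this idea twice. In §2, words covered by long repetitions have an entropy gap. Combined with inclusion–exclusion in the style of Goulden–Jackson [GJ], this gives meromorphic continuation. Buzzi [Bu] used an entropy gap for a similar purpose for zeta functions. In §§4–6, every word is split into a core that can be continued by a fixed infinite word and a suffix with subexponentially many possibilities. Gluing the cores shows that the leading pole is simple.

*Notation.* Positions start at 0, and $w[i,j)=w_i\cdots w_{j-1}$. The reversal of $w$ is $\tilde w$, and $\varnothing$ is the empty word. The constant $C$ may change from line to line.

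## 2. The entropy gap and Theorem A

Call a word *$K$-admissible* if all its factors of length at most $K+1$ lie in $L$.

**Lemma 1.** For every large $K$ there is $\theta\in(1,\alpha)$ with the following property. The number of $K$-admissible words of length $n$ in which at least half the positions lie in forbidden factors is $O(\theta^n)$.

*Proof.* Put $\eta=(\beta-1)/\beta$, so that $e(p)\ge\eta(p+e(p))$. Choose $\alpha_1>\alpha$ with $\alpha_1^{1-\eta/4}<\alpha$, and then $K_0$ with $c_{K_0}\le\alpha_1^{K_0}$. For $K\ge K_0$, there are at most $d^{K_0}\alpha_1^\ell$ admissible words of length $\ell$.

A minimal family of intervals with a given union splits into two families of disjoint intervals. So each word to be counted has disjoint forbidden factors of total length at least $n/4$. Each has length greater than $K$, so there are at most $n/K$ of them. Their positions and periods are specified by three sets of at most $n/K$ positions, which gives at most $(3K)^{3n/K}$ choices.

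The last $e(p)$ letters of each factor are determined by earlier letters. The other letters form at most $n/K+1$ admissible words, of total length at most $(1-\eta/4)n$. The count is therefore at most
$$(3K)^{3n/K}\,d^{K_0(n/K+1)}\,\alpha_1^{(1-\eta/4)n}.$$
Take $K$ large. ∎

Fix such a $K$. Consider the graph with vertex set $L_K$ and edge set $L_{K+1}$, each edge going from its prefix to its suffix. A path $\gamma$ with $|\gamma|=n$ edges spells an admissible word $w$ of length $n+K$. Call $\gamma$ *legal* if $w\in L$.

Cutting $\gamma$ at its vertex $j$ gives the words $w[0,j+K)$ and $w[j,n+K)$. A factor of $w$ lies in one of these unless it contains both positions $j-1$ and $j+K$. In that case we say it *crosses* $j$.

Let $G_n(a,b)$ count the legal paths with $n$ edges from $a$ to $b$, and let $G(z)=\sum G_nz^n$. The entries of $G_n$ sum to $c_{n+K}$. Define
$$\omega(\gamma)=\sum(-1)^j,$$
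summed over all factorizations $\gamma=\gamma_1\cdots\gamma_j$ into nonempty legal paths. For empty paths put $\omega=1$. For nonempty $\gamma$,
$$\sum_{\gamma=\gamma'\gamma'',\ \gamma''\text{ legal}}\omega(\gamma')=0, \tag{2}$$
where $\gamma'$ or $\gamma''$ may be empty. Hence the matrix $D(z)$ with entries $\sum_{\gamma:a\to b}\omega(\gamma)z^{|\gamma|}$ satisfies $DG=I$.

**Lemma 2.** We have $|\omega|\le1$ and $\sum_{|\gamma|=n}|\omega(\gamma)|=O(\theta^n)$.

*Proof.* Let $s_j$ be the sum of $\omega$ over the prefixes of $\gamma$ with at most $j$ edges, so $s_{-1}=0$ and $s_0=1$. For $j\ge1$, let $a(j)<j$ be least such that the subpath from vertex $a(j)$ to vertex $j$ is legal. By (2), $s_j=s_{a(j)-1}$. Thus every $s_j$ is 0 or 1, and $|\omega|\le1$.

If some interior vertex is crossed by no forbidden factor, then adding or removing a cut there is a sign-reversing involution, and $\omega(\gamma)=0$. So if $n\ge2$ and $\omega(\gamma)\ne0$, forbidden factors cover the whole word. Apply Lemma 1. ∎

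Thus $D$ and $\Delta=\det D$ are analytic in $|z|<1/\theta$, and $G=D^{-1}$ is meromorphic there. The function $\Delta$ has no zero in $|z|<1/\alpha$. By Pringsheim's theorem it vanishes at $1/\alpha$.

Let $z_1,\dots,z_R$ be the zeros of $\Delta$ on $|z|=1/\alpha$, with multiplicity. We will see that this is the $R$ of Theorem A. Choose $\vartheta\in(\theta,\alpha)$ so that $\Delta$ has no other zero in $|z|\le1/\vartheta$.

**Proof of A(1) and A(4).** The principal parts of $G$ give $c_n=n^k\alpha^n(Q(n)+o(1))$, where $Q$ is a nonzero trigonometric polynomial. By almost periodicity, $|Q|$ is bounded below on a set of integers with bounded gaps. Since $c_{n+1}\le dc_n$, we get $c_n\asymp(n+1)^k\alpha^n$.

For rational $\beta$, the coefficients of $D$ are computable and have a geometric bound. So the derivatives of $\Delta$ are computable near $1/\alpha$. The number $1/\alpha$ is a simple real zero of one of them, and is therefore computable. ∎

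We will often use the following consequence of A(1):
$$c_a\,c_{n-a-q}\le C(a+1)^k\alpha^{-q}c_n. \tag{3}$$
It bounds the number of words in $L_n$ whose letters in $[a,a+q)$ are determined, by a given rule, from the other letters.

**Lemma 3.** We have $c_n^\circ=\sum_{j=1}^Rz_j^{-n}+O(\vartheta^n)$.

*Proof.* Since $\operatorname{tr}(zG'D)=-z\Delta'/\Delta$, the coefficient of $z^n$ in this trace is $\sum z_j^{-n}+O(\vartheta^n)$.

Now compute the coefficient combinatorially, for $n>K$. The factor $zG'$ marks an edge, which we take as the origin of a closed path. So the coefficient is $\sum_w\chi(w)$, summed over words $w$ of length $n$ whose periodic extension $w^\infty$ is admissible. Here $\chi(w)=\sum(-1)^{\#E-1}$, summed over the nonempty sets $E\subset\mathbb Z/n$ of vertices that cut the closed path into legal arcs. Fixing the arc that contains the marked edge and using $|\omega|\le1$ gives $|\chi(w)|\le n^2$.

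Call $w$ *exceptional* if $w^\infty$ is covered by forbidden factors of length at most $n+K$. Suppose $w$ is not exceptional. Then some vertex $j$ is crossed by no such factor. Adding or removing $j$ cancels every term of $\chi(w)$ except that of $E=\{j\}$. Thus $\chi(w)$ is 1 if $w^\infty$ has no forbidden factor of length at most $n+K$, and is 0 otherwise. A forbidden factor with length in $(n,n+K]$ would make $w$ exceptional. Hence $\chi(w)$ is the indicator that $w$ is circular.

Suppose $w$ is exceptional. Take a longest forbidden factor of length $\lambda\le n+K$, and the window of length $n+K$ that begins with it. Forbidden factors inside the window cover its first $\lambda$ positions, and they miss at most $\lambda$ positions. By Lemma 1 there are $O(n\theta^n)$ exceptional words. The total error is $O(n^3\theta^n)$. ∎

By simultaneous Diophantine approximation, $(\alpha z_j)^n\to1$ for all $j$ along some sequence of $n$. This proves **A(2)**. Lemma 3 also shows that the multiset $\{z_j\}$ does not depend on $K$.

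**Proof of A(3).** Let $\nu_w$ be the invariant probability on the orbit of $w^\infty$. Define measures on the compact space of invariant probabilities of the full shift by
$$\Lambda_n=\alpha^{-n}\sum_{w\text{ circular},\,|w|=n}\delta_{\nu_w}.$$
Take a subsequence along which $(\alpha z_j)^n\to1$ for all $j$ and $\Lambda_n\to\Lambda$.

Let $\psi$ be real and locally constant. After shifting $\psi$ and increasing $K$, it is a function on edges. Give each edge the weight $\exp(\tau\psi)$, with $\tau\in\mathbb C$ small. This changes the weight of a path of length $n$ by a factor of modulus at most $\exp(n|\tau|\|\psi\|)$.

The weighted determinant is therefore analytic in $(z,\tau)$ and has $R$ zeros $z_j(\tau)$ in $|z|\le1/\vartheta$. The proof of Lemma 3 gives, uniformly for small $\tau$,
$$\sum_{w\text{ circular},\,|w|=n}\exp\Big(n\tau\!\int\!\psi\,d\nu_w\Big)=\sum_jz_j(\tau)^{-n}+O(\vartheta^n). \tag{4}$$

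The zeros have Puiseux expansions in $\tau$. Convergence of the weighted $G$ gives $|z_j(\tau)|\ge\alpha^{-1}\exp(-|\tau|\|\psi\|)$. A nonconstant term of exponent less than 1 would violate this on some branch. Hence
$$z_j(\tau)=z_j\exp(-\lambda_j\tau+o(\tau))$$
for some $\lambda_j\in\mathbb C$. Putting $\tau=s/n$ in (4) gives
$$\int\exp\Big(s\!\int\!\psi\,d\nu\Big)\,d\Lambda(\nu)=\sum_j\exp(\lambda_js)\qquad(s\in\mathbb C).$$

So the image of $\Lambda$ under $\nu\mapsto\int\psi\,d\nu$ integrates each polynomial $q$ to $\sum q(\lambda_j)$. Take $q(x)=\prod(x-\lambda_j)(x-\bar\lambda_j)$, and then interpolating polynomials. This shows that the image is $\sum\delta_{\lambda_j}$ and that the $\lambda_j$ are real. Any $R+1$ distinct measures are separated by a single $\psi$, so $\operatorname{supp}\Lambda$ has at most $R$ points.

Let $\nu$ be an MME. Its entropy on words of length $n$ is at least $n\log\alpha$. By Jensen's inequality, for small $\tau>0$ the total weight of legal paths of length $n$ is at least $\alpha^n\exp(n\tau\int\psi\,d\nu)$. Hence some zero satisfies $|z_j(\tau)|\le\alpha^{-1}\exp(-\tau\int\psi\,d\nu)$. Letting $\tau\to0$,
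$$\int\psi\,d\nu\le\max_j\lambda_j=\max_{\nu'\in\operatorname{supp}\Lambda}\int\psi\,d\nu'.$$
As $\psi$ was arbitrary, $\nu$ lies in the convex hull of $\operatorname{supp}\Lambda$. Distinct ergodic measures are linearly independent, so at most $R$ of them are MMEs. ∎

## 3. Reduction of Theorem B to $R=1$

**Proposition 4.** If $R=1$, then all the conclusions of Theorem B hold.

*Proof.* At a simple zero of $\det D$, the adjugate of $D$ has rank one. So there are vectors $x,y$ with
$$G_n=\alpha^nxy^{\mathsf T}+O(\vartheta^n). \tag{5}$$
Together with Lemma 3, this gives both counting formulas.

Inverting (2) gives
$$\mathbf 1[\gamma\text{ legal}]=\sum_{\gamma=\gamma_1\cdots\gamma_j}\ \prod_i(-\omega(\gamma_i)), \tag{6}$$
summed over factorizations into nonempty paths. Call the endpoints of these paths *cuts*.

*A limit measure.* Count the legal paths with vertices indexed by $[-N,b+N']$ and a prescribed part on $[0,b]$. Group the terms of (6) by the last cut $-i\le0$ and the first cut $b+i'\ge b$. The count equals
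$$\sum_{i\le N,\ i'\le N'}\mathbf 1^{\mathsf T}G_{N-i}\,W_{i,i'}\,G_{N'-i'}\mathbf 1 .$$
The matrices $W_{i,i'}$ do not depend on $N,N'$, and $\|W_{i,i'}\|\le C_b\theta^{i+i'}$ by Lemma 2. By (5) and dominated convergence, the uniform distributions on legal paths converge locally as $N,N'\to\infty$ independently. The limit is a shift-invariant probability $\mu$ on $X$.

*The Bernoulli property.* Take a uniform legal path on $[-N,n+N']$. Let $J(u,v)$ be the joint law of its parts $u$ on $[-N,0]$ and $v$ on $[n,n+N']$.

The terms of (6) with no cut in $[0,n]$ have total absolute value at most
$$C\sum_{l,l'\ge0}\alpha^{N-l}\theta^{l+n+l'}\alpha^{N'-l'}\le C\alpha^{N+N'}\theta^n .$$
Group the other terms by their first and last cuts $i$ and $n-i'$ in $[0,n]$. They contribute
$$\sum_{i+i'\le n}A_i(u)\,G_{n-i-i'}\,B_{i'}(v),$$
with row vectors $A_i(u)$ and column vectors $B_{i'}(v)$. The same estimate gives
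$$\sum_u\|A_i(u)\|\le C\alpha^N\theta^i,\qquad \sum_v\|B_{i'}(v)\|\le C\alpha^{N'}\theta^{i'}.$$

Insert (5), extend the main term to all $i,i'\ge0$, and normalize. We obtain $\|J-a\otimes b\|_1\le C(\vartheta/\alpha)^n$ for functions $a,b$ of bounded $\ell^1$ norm. Summing over one variable at a time shows that $J$ is also within $C(\vartheta/\alpha)^n$ of the product of its marginals.

The bound is uniform in $N,N'$, so $\mu$ is weak Bernoulli. By the Friedman–Ornstein theorem [FO], it is isomorphic to a Bernoulli shift.

*Uniqueness.* We use Bowen's entropy estimate, as in [CT]. For an MME $\nu$ and a nonempty set $E\subset L_n$,
$$n\log\alpha\le\log2+\nu(E)\log\#E+(1-\nu(E))\log c_n.$$
Hence $\nu(E)\log(c_n/\#E)\le C$. Apply this to the long words whose central part lies in a given clopen set $U$. In the limit, $\nu(U)\le C/\log(1/\mu(U))$.

Approximation by clopen sets gives $\nu\ll\mu$. Since $\mu$ is ergodic, $\nu=\mu$. Every nonempty subshift has an MME, so $\mu$ is the unique one. ∎

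**Condition (1) implies $R=1$.** We use the counting argument of [BR]. Put $\lambda=d/2$. Induction gives
$$c_{n+1}\ge dc_n-\sum_pc_{n+1-e(p)}\ge(d-\lambda S)c_n\ge\lambda c_n .$$

Next we show $c_nc_m\le c_{n+m}/(1-S)$ by induction on $n+m$. Let $u\in L_n$ and $v\in L_m$ with $uv\notin L$. Take a forbidden factor of $uv$ that ends earliest. Given its period $p$, it has at most $p+e(p)$ possible positions. Deleting its last $e(p)$ letters leaves two words of $L$, which determine $uv$. Therefore
$$c_nc_m\le c_{n+m}+\sum_p(p+e(p))\frac{\lambda^{-e(p)}c_{n+m}}{1-S}=\frac{c_{n+m}}{1-S}.$$
Fekete's lemma gives $c_n\le\alpha^n/(1-S)$. So $R\le1/(1-S)<2$, and the integer $R$ equals 1. ∎

**From now on, $\beta\ge2$.**

## 4. An explicit infinite word

Let $\mathbf t=0110100110010110\cdots$ be the Thue–Morse word. Let $\mathbf v=012021012102012\cdots$ be given by $\mathbf v_n=1+\mathbf t_n-\mathbf t_{n+1}$. We use the following classical facts.

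- The word $\mathbf t$ has no factor of exponent greater than 2. The word $\mathbf v$ is square-free and avoids $010$ and $212$.
- Both words are uniformly recurrent and have $O(q)$ factors of length $q$.
- Their factor sets are closed under reversal, and under $0\leftrightarrow1$ and $0\leftrightarrow2$ respectively.
- In $\mathbf t$, all occurrences of $00$ and $11$ have the same parity. In $\mathbf v$, all occurrences of $1$ have the same parity. In particular, $\mathbf t$ avoids $00100$ and $11011$, and $\mathbf v$ avoids $1021$.
- Each factor of either word has two occurrences at distance $2^j$, for every large $j$. To see this, apply the Thue–Morse substitution $j$ times to the factor $00$.

Let $Y$ be the set of finite or right-infinite words all of whose factors occur in the base word given below. Define words $g,h,f$ by the same table.

| Case | Parameters | Base | $g$ | $h$ | $f$ |
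|---|---|---|---|---|---|
| I | $d\ge3,\ \beta\ge2^+$ | $\mathbf t$ | $\varnothing$ | $2$ | $\varnothing$ |
| I | $d\ge4,\ \beta=2$ | $\mathbf v$ | $\varnothing$ | $3$ | $\varnothing$ |
| II | $d=2,\ \beta\ge(7/3)^+$ | $\mathbf t$ | $\varnothing$ | $0011$ | $011001011010$ |
| III | $d=3,\ \beta=2$ | $\mathbf v$ | $12$ | $010201210201$ | $02101$ |

In Case II, $f=\mathbf t[6,18)$. In Case III, $f=\mathbf v[3,8)$. Fix an infinite $t\in Y$ that begins with $f$, and put
$$r=ht.$$
Let $\Pi$ be the group of all letter permutations in Case III, and the trivial group otherwise. Note that $|hf|\le17$.

**Lemma 5.**

(a) The last letter of $h$ followed by $f$ is not in $Y$. Consequently $r[0,17)$ occurs only once in $r$.

(b) If $F\in Y$ begins with $f$, then $ghF\in L$.

(c) Let $u\in L$ end with $g$, and suppose $ur\notin L$. Then either $u$ is a prefix of $r[1,\infty)$ or of $r[2,\infty)$, or $ur$ has a forbidden factor whose period $p$ and starting position $s$ satisfy $s\le|u|-p$.

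*Proof.* **Case I.** Every letter of a forbidden word has a copy at distance $p$ inside that word. The letter $h$ does not occur in $Y$. All three claims follow.

**Case II.** (a) By parity, an occurrence of $1f$ in $\mathbf t$ would begin with the blocks $1|01|10|01|01|10$. Their preimage under the substitution is $001001$, which is not a factor of $\mathbf t$.

(b) It suffices to treat $\beta=(7/3)^+$, where $e(p)=p+\lfloor p/3\rfloor+1$. The word $hF$ begins with $0011011001011010$, and a forbidden factor must start at some $s\le3$.

If $s=3$, its length is at most $2p+1$, so $p\le2$. If $s\le2$, then $s+e(p)\le6$, because $11011$ occurs only at position 2. Periods 1 and 2 are excluded by inspection. The remaining pairs $(p,s)=(3,0),(3,1),(4,0)$ are excluded by $r_0\ne r_3$, $r_5\ne r_8$ and $r_1\ne r_5$ respectively.

(c) A forbidden factor starts in $u$ and ends in $r$. Suppose $s>|u|-p$. Then $p\ge2$, and the first $e(p)+1$ letters of $r$ have period $p$. So $r$ and $r[p,\infty)$ share a prefix of length at least $\lfloor p/3\rfloor+2$.

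But their common prefix has length 3 for $p=7$, and at most 1 for the other $p\in[2,14]$. For $p\ge15$ it has length at most 6, since $11011$ does not recur. This is a contradiction.

**Case III.** (a) The word $1f$ contains $1021$.

(b) Index $ghF$ so that $h$ starts at 0. Its letters in positions $-2,\dots,13$ form $1201020121020102$, which is square-free by inspection. Since $F$ is square-free, any square contains the occurrence of $1021$ at position 11. This is the only occurrence of $1021$, so the second half of the square starts at 12, 13 or 14.

It cannot start at 12, because $021$ does not occur earlier. If it starts at 13 or 14, the square must start at 11, because the $010$ at position 10 has no later copy. But $1021$ and $102101$ are not squares.

(c) Put $i=|u|$. Take an earliest-ending square in $ur$, starting at $s$, with its second half starting at $i+j$. By (b), $s\le i-3$. If $j\le0$ we are done, so suppose $j\ge1$.

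The first half contains $120$, ending at position $i$. This word does not occur in $r[0,17)=01020121020102101$, so $p\ge17$. If $j\ge3$, the first half contains the initial $010$ of $r$, whose copy would lie in $t$. This is impossible, so $j\in\{1,2\}$.

Both halves equal $r[j,j+p)$. If $s=0$, then $u$ is a prefix of $r[j,\infty)$. If $s>0$, consider the letter before the square.

- For $j=2$, the square begins with $020$. The preceding letter is 1, since $00$ and $2020$ would be earlier squares.
- For $j=1$, the square begins with $10201210201$. The preceding letter is 0, since $11$ and $(210201)^2$ would be earlier squares.

In both cases that letter is $r_{j-1}$. So the square can be shifted one place to the left, contradicting its choice. ∎

**Lemma 6.** In Case III:

(a) If $u\,01020\in L$ and $|u|\ge3$, then $u$ ends with $12$.

(b) Every word in $L_{11}$ contains $\pi(120102)$ for some $\pi\in\Pi$.

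*Proof.* (a) The word $u$ ends with 2. If it ended with $02$, the next letter to the left would create $00$, $2020$ or $(1020)^2$.

(b) Positions $4,\dots,9$ contain a factor $aba$, since otherwise they would spell $abcabc$. Rename this factor $010$. Both its neighbours are 2. If $20102$ is preceded by 1, we are done. Otherwise it is preceded by 0, and square-freeness forces the extension $21020102$. This begins with $210201$, which is $120102$ with 1 and 2 exchanged. ∎

To rule out periodicity, we need variants of $r$ whose tails have different parity. The *phase* of an infinite word with a tail in $Y$ is the parity of the positions of $00$ and $11$ in that tail (base $\mathbf t$), or of the letter 1 (base $\mathbf v$).

Call a word *standard* if it lies in $\pi Y$ for some $\pi\in\Pi$. A word *has $J$ pieces* if it is a concatenation of at most $J$ words, each standard or a single letter.

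**Lemma 7 (detours).** For every $\pi\in\Pi$ and $P\ge17$ there are infinite words $\rho^0,\rho^1\in L$ with tails in $Y$ and opposite phases, such that each of them

- begins with $\pi r[0,P)$,
- has 17 pieces, and
- contains its prefix of length 17 only once.

*Proof.* **Case I.** Take $h\,t[0,n)\,h\,t'$ for $n=P$ and $n=P+1$, where $t'\in Y$ is infinite and $t'_0\ne t_0$. A forbidden factor would contain both letters $h$ and have period $n+1$. That would force $t_0=t_0'$.

**Case II.** Take $\rho^0=r$. Let $\bar r=1100100\cdots$ be the complement of $r$. The word $110010$ occurs in $f$, so we can choose $i\ge P$ with $r[i,i+6)=110010$. Put $\rho^1=r[0,i)\bar r$.

If $\rho^1\notin L$, the proof of Lemma 5(c), complemented, gives a forbidden factor starting at or before $i-p$. This factor must reach position $i+6$. So $1100100$ occurs in $r[0,i+6)$, which is impossible because $r$ avoids $00100$.

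The word $11011$ occurs only once in $\rho^1$. The old tail has $11$ at position $i$, and the new tail has $00$ at position $i+5$, so the phases differ.

**Case III.** Write $Y_a=\pi Y$ when $\pi(1)=a$. Words in $Y_a$ avoid $bab$ for both letters $b\ne a$. The phase of a tail in $Y_a$ is the parity of the positions of $a$.

*Switching.* Let $\rho$ be square-free with a tail in $Y_a$, and let $b\ne a$. We claim that $\rho$ can be changed, arbitrarily far out, into a square-free word with a tail in $Y_b$ and the opposite phase.

By symmetry take $a=0$ and $b=1$, with $\rho[n_0,\infty)\in Y_0$. Since $\mathbf v[5,14)=101210201$, we have $010201210\in Y_0$ and $102012101\in Y_1$. Fix an infinite $t'\in Y_1$ that begins with $102012101$, and fix $q>n_0$ with $t'[q,q+3)=101$. Choose a large $i$ with $\rho[i-1,i+8)=010201210$, and put $\rho'=\rho[0,i)t'$.

The words $\rho$ and $\rho'$ agree on $[0,i+8)$. So a square in $\rho'$ contains positions $i-1$ and $i+8$. Let $p$ be its period.

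The $010$ at position $i-1$ has no later copy. Hence the second half starts at or before $i+1$, and $p\le i+1$. The $101$ at position $i+6$ then lies in the second half, and its copy must start before $n_0$. So $p>i+6-n_0$.

For large $i$, the second half therefore also contains the $101$ at position $i+q$. Its copy starts in $[q-1,q+n_0)$, inside the $Y_0$ part, which is impossible. Thus $\rho'$ is square-free. The phase changes from $i-1$ to $i$, which proves the claim.

Now start from $\pi r$, whose tail lies in some $Y_a$. If $a=1$, use no switch for $\rho^0$, and the switches $1\to0\to2\to1$ for $\rho^1$. If $a\ne1$, reach $Y_1$ by one switch and by two switches respectively.

Consecutive standard segments overlap in eight letters. So every factor of length 9 that starts at a position $\ge12$ is standard. But $r[8,17)=020102101$ is not standard, since it contains $020$, $010$ and $101$. The prefix of length 17 could therefore recur only at a shift of at most 3, and this would create a square. ∎

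## 5. Decomposition and gluing

The next lemma follows longest matches with $r$. This device was used with single-letter markers in [Ru], and markers relative to the Thue–Morse word were used in [PS].

**Lemma 8.** Let $x\in L$ be finite or right-infinite. Let $\ell(i)$ be the length of the longest common prefix of $r$ and the suffix of $x$ starting at $i$. Suppose that $x[0,i)$ ends with $g$, that it is not a prefix of $r[1,\infty)$ or $r[2,\infty)$, and that $x[0,i)r\notin L$. Then there is $1\le p\le i$ such that:

(a) $\ell(i-p)>\ell(i)$;

(b) $x[i-p,i)$ is a prefix of $r$ followed by letters each equal to the letter $p$ places earlier;

(c) $\ell(i-p)\ge2p-i$.

*Proof.* Lemma 5(c) gives a forbidden factor of $x[0,i)r$ on an interval $[s,s+p+e(p))$ with $s\le i-p$. Since $x\in L$, this interval contains position $i+\ell(i)$. Shifting back by $p$ gives (a).

By periodicity, positions $[i-p,s+e(p))$ of $x[0,i)r$ spell a prefix of $r$. Since $e(p)\ge p$, all later positions of the factor copy the letter $p$ places earlier. This gives (b) and (c). ∎

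The good cores form the set
$$\mathcal G=\{u:\ u\,\pi r\in L\text{ for some }\pi\in\Pi\}.$$

**Lemma 9 (decomposition).** Each finite $w\in L$ can be assigned a factorization $w=uv$ with $u\in\mathcal G$, in such a way that for each $u$ at most $b_n=\exp(o(n))$ suffixes $v$ of length $n$ occur. The bound $b_n$ does not depend on $u$.

*Proof.* In Cases I and II, put $i_0=|w|$. In Case III, take $u=\varnothing$ if $|w|<11$. Otherwise Lemma 6(b) gives $i_0\ge|w|-11$ with $w[i_0-2,i_0+4)=\pi(120102)$. Rename the letters so that $\pi$ is the identity.

Apply Lemma 8 as long as possible. This gives $i_0>i_1>\dots>i_N$, with $\ell(i_j)$ strictly increasing.

If $w[0,i_N)r\in L$, put $u=w[0,i_N)$. Otherwise $w[0,i_N)$ is a prefix of $r[1,\infty)$ or $r[2,\infty)$, or it does not end with $g$. In the last case we are in Case III with $\ell(i_N)\ge5$, so $i_N\le2$ by Lemma 6(a). In all these cases put $u=\varnothing$. There are then boundedly many possibilities for $w[0,i_N)$, given $i_N$.

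Since $\ell(i_j)\ge j$ and $r[0,17)$ does not recur in $r$, we have $i_j-i_{j+1}>j-17$. Thus $N=O(\sqrt n)$, where $n=|v|$.

By Lemma 8(b), the word $v$ is determined by $u$, the positions $i_j$, one prefix length for each step, and a bounded amount of further data. This gives at most $C(n+1)^{O(\sqrt n)}$ possibilities. ∎

For $M\ge2$, call $u$ *$M$-tame* if the following holds for every $q\ge M$. The last $q^2$ letters of $u$ (all of $u$, if it is shorter) contain no standard word of length $q$, and no word of length $q$ at two different positions.

By (3), the number of words in $L_n$ that are not $M$-tame is at most
$$Cc_n\sum_{q\ge M}q^{4+2k}\alpha^{-q}. \tag{7}$$

**Lemma 10.**

(a) For every $\varepsilon>0$ there are $T,M$ such that, for every $n$, all but $\varepsilon c_n$ words of $L_n$ have an $M$-tame prefix in $\mathcal G$ of length at least $n-T$.

(b) There are $M_0$ and $\delta>0$ such that, for every $n$, at least $\delta c_n$ words $u\in L_n$ are $M_0$-tame and satisfy $ur\in L$.

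*Proof.* (a) By Lemma 9 and (3), the number of words whose suffix $v$ is longer than $T$ is at most
$$\sum_{j>T}b_jc_{n-j}\le Cc_n\sum_{j>T}b_j\alpha^{-j}.$$
Choose $T$ to make this at most $\varepsilon c_n/2$. Then choose $M$ by applying (7) to the $T+1$ possible lengths of the core.

(b) Apply (a) with $\varepsilon=1/2$ to $L_{n+T}$. By pigeonhole and symmetry under $\Pi$, for some length in $[n,n+T]$ there are at least $c_n/C$ tame words $u$ with $ur\in L$. Their suffixes of length $n$ have the same two properties, and each suffix arises at most $d^T$ times. ∎

The next lemma says that a tame word contributes little to a long repetition.

**Lemma 11.** Let $u$ be $M$-tame and let $H$ have $J$ pieces. Suppose $uH$ has a factor of period $p$ and length $\lambda\ge M^2$ that ends in $H$. Then at most $(J+1)\lceil\sqrt\lambda\rceil$ of the first $\lambda-p$ letters of this factor lie in $u$.

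*Proof.* Put $q=\lceil\sqrt\lambda\rceil$. The letters in question form an interval within the last $q^2$ letters of $u$. Its translate by $p$ splits into at most $J+1$ intervals: one in $u$, and the others in pieces of $H$. By tameness, each has length less than $q$. ∎

**Lemma 12 (gluing).** For every $M$ there is $P$ with the following property. If $u$ is $M$-tame and $u\,\pi r\in L$, then $u\rho\in L$ for both detours $\rho$ given by Lemma 7 for $(\pi,P)$.

*Proof.* A forbidden factor of $u\rho$ starts in $u$ and has length $\lambda>P$. Also $\lambda-p\ge\lambda/2$. For large $P$, Lemma 11 shows that its first $\lambda-p$ letters include $\rho[0,17)$. This prefix then recurs in $\rho$, a contradiction. ∎

For $m\ge51$, let $y_m$ be the reversal of $r[0,m)$. Let $U_m$ be the set of words in $L$ that end with $y_m$ and have no suffix of length $\lambda\ge51$ with a period $p\le2\lambda/3$. The sets $U_m$ decrease with $m$. By Lemma 5(a), $y_m\in U_m$.

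Let $\rho$ be an infinite word with a tail in $Y$. An *$m$-closing* of $\rho$ is a prefix of $\rho$ that ends with the reversal of $t[0,m)$, followed by $\tilde h$. Arbitrarily long closings exist.

**Lemma 13 (closing).** Fix $\rho,M,m$. Every sufficiently long $m$-closing $H$ of $\rho$ satisfies $uH\in U_m$ for all $M$-tame $u$ with $u\rho\in L$.

*Proof.* Write $H=aF\tilde h$, where $a$ is a fixed prefix of $\rho$ and $F\in Y$ is long. We claim that no factor of $uH$ ending inside $\tilde h$ has length $\lambda\ge51$ and a period $p\le2\lambda/3$.

Such a factor has $\lambda-p\ge17$. Its last 17 letters contain $\tilde f$ followed by the first letter of $\tilde h$. This word is not in $Y$, and it has a copy $p$ places earlier. The copy must start before $F$, so $p>|F|-|f|$.

Shorten the factor from the left to length $\lceil3p/2\rceil$. Its first $\lceil p/2\rceil$ letters end before position $|ua|+17$. So at least $p/2-|a|-17$ of them lie in $u$. For long $F$ this contradicts Lemma 11, because $H$ has $|a|+|h|+1$ pieces. The claim follows.

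A forbidden factor of $uH$ must end in $\tilde h$. By the claim it has length at most 50, so it lies in $F\tilde h$. This is excluded by the reversal of Lemma 5(b). Hence $uH\in L$, and the claim gives $uH\in U_m$. ∎

Let $N_n(u,v)$ be the number of words $w$ of length $n$ with $uwv\in L$.

**Lemma 14.** There are numbers $\varepsilon_m\to0$ such that, for all $u\in U_m$ and all $n,v$,
$$0\le N_n(y_m,v)-N_n(u,v)\le\varepsilon_mc_{n+|v|}.$$

*Proof.* Suppose $y_mwv\in L$ but $uwv\notin L$. A forbidden factor of $uwv$ contains more than $m$ letters of $u$. By the definition of $U_m$, it contains fewer than $3p/2$ of them.

Thus $p>2m/3$, and the last $\lceil p/2\rceil$ letters of the factor lie in $wv$. These letters are determined by earlier ones. For each $p$ there are $O(p)$ possible positions, all within distance $O(p)$ of the start of $w$. By (3) we may take $\varepsilon_m=C\sum_{p>2m/3}p^{k+1}\alpha^{-p/2}$. ∎

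## 6. Proofs of Theorems B and C

### Step 1: there is no polynomial factor

Reversing Lemma 10(b) gives $N_n(y_m,\varnothing)\ge\delta c_n$. By Lemma 14, for all large $m$,
$$N_n(u,\varnothing)\ge\tfrac\delta2c_n\qquad(u\in U_m,\ n\ge0). \tag{8}$$
Fix such an $m$ and a long $m$-closing $H$ of $r$. Lemma 10(b), Lemma 13 and (8) give
$$c_{2n+|H|}\ge\tfrac12\delta^2c_n^2 .$$
Since $c_n\asymp(n+1)^k\alpha^n$, this forces $k=0$. Hence $c_n\le C\alpha^n$, and all poles of $G$ on $|z|=1/\alpha$ are simple.

### Step 2: eigenfunctions

Fix $\zeta$ with $|\zeta|=1$. By a diagonal argument, choose a sequence of $N$ along which
$$\varphi_{\zeta,v}(u)=\lim\frac1N\sum_{n<N}(\alpha\zeta)^{-n}N_n(u,v)$$
exists for all $u,v$, both for this $\zeta$ and for $\zeta=1$. Put $\varphi=\varphi_{1,\varnothing}$. Then
$$|\varphi_{\zeta,v}|\le\varphi\le C,\qquad \sum_{a}\varphi_{\zeta,v}(ua)=\alpha\zeta\,\varphi_{\zeta,v}(u), \tag{9}$$
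where $a$ runs over the alphabet.

Fix $v$. By (8), $\varphi\ge\delta/2$ on $U_m$ for large $m$. By Lemma 14, the oscillations of $\varphi$ and $\varphi_{\zeta,v}$ on $U_m$ tend to zero. So there is $\kappa\in\mathbb C$ with
$$\eta_m:=\sup_{U_m}\big|\varphi_{\zeta,v}/\varphi-\kappa\big|\longrightarrow0 .$$

**Proposition 15.** If $\zeta=1$, then $\varphi_{\zeta,v}=\kappa\varphi$. If $\zeta\ne1$, then $\varphi_{\zeta,v}=0$.

*Proof.* By (9), it suffices to consider a word $u_0$ with $\varphi(u_0)>0$. Let $(u_n)$ be the Markov chain that starts at $u_0$ and moves from $u$ to $ua$ with probability $\varphi(ua)/(\alpha\varphi(u))$. By (9),
$$\xi_n=\zeta^{-n}\varphi_{\zeta,v}(u_n)/\varphi(u_n)$$
is a bounded martingale. It converges almost surely to some $\xi_\infty$, and $\xi_0=\mathbb E\xi_\infty$. Its increments are orthogonal, so almost surely, for every $j$,
$$\sum_n\mathbb E\big(|\xi_{n+j}-\xi_n|^2\mid u_n\big)<\infty. \tag{10}$$

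Each value of $u_n$ has probability at most $C\alpha^{-n}$, with $C$ depending on $u_0$. By Lemma 10(a) and Step 1, for every large $n$ the chain visits an $M$-tame word of $\mathcal G$ during $[n-T,n]$ with probability at least $1-C\varepsilon$. So such visits occur infinitely often with probability at least $1-C\varepsilon$.

Let $\varepsilon\to0$. Almost surely there are $M$, $\pi$ and an infinite set $I$ of times such that $u_n$ is $M$-tame and $u_n\pi r\in L$ for all $n\in I$. Fix such a sample path, on which (10) holds and $\xi_n$ converges.

Take the detours $\rho^0,\rho^1$ of Lemma 12, and a large $m$. Let $H$ be any sufficiently long $m$-closing of either detour. By Lemmas 12 and 13, $u_nH\in U_m$ for all $n\in I$. The probability that the chain appends $H$ to $u_n$ is
$$\alpha^{-|H|}\varphi(u_nH)/\varphi(u_n),$$
which is bounded below on $I$. So (10) gives
$$\limsup_{n\in I}\big|\zeta^n\xi_\infty-\zeta^{-|H|}\kappa\big|\le\eta_m. \tag{11}$$

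If $\zeta=1$, letting $m\to\infty$ gives $\xi_\infty=\kappa$ almost surely. Hence $\xi_0=\kappa$. If $\kappa=0$, we get $\xi_0=0$ in the same way, for any $\zeta$.

It remains to show that $\kappa\ne0$ forces $\zeta=1$. By (11), any two long $m$-closings $H,H'$ satisfy
$$\big|\zeta^{|H|-|H'|}-1\big|\le2\eta_m/|\kappa|. \tag{12}$$
For every large $j$, the detour $\rho^0$ has long closings whose lengths differ by $2^j$. Since $m$ is arbitrary, $\zeta^{2^j}\to1$. The point 1 is repelling for squaring, so $\zeta$ is a root of unity whose order is a power of 2.

Long closings of $\rho^0$ and $\rho^1$ have lengths of opposite parity, because the phases differ. For large $m$, (12) then shows that an odd power of $\zeta$ equals 1. Hence $\zeta=1$. ∎

### Step 3: proof of Theorem B

For $u,v\in L_K$ we have $G_{n+K}(u,v)=N_n(u,v)$. So the matrix $(\varphi_{\zeta,v}(u))_{u,v\in L_K}$ equals the residue of $G$ at $1/(\alpha\zeta)$, up to a nonzero scalar.

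By Proposition 15, the only pole of $G$ on $|z|=1/\alpha$ is $1/\alpha$, and the residue there has rank one. Hence $\det G=1/\Delta$ has at most a simple pole at $1/\alpha$, and no other pole on that circle. Thus $R=1$, and Proposition 4 completes the proof. ∎

### Proof of Theorem C

Let $x\in L$ be right-infinite with prefix $u$. We first show that $u$ has an infinite continuation in $L$ with a standard tail.

Suppose $x$ itself has no standard tail. In Case III, use Lemma 6(b) to rename the letters so that $120102$ occurs infinitely often. All the values $\ell(i)$ of Lemma 8 are finite. For large $i$, the word $x[0,i)$ is not a prefix of $r[1,\infty)$ or $r[2,\infty)$. Put $\ell^*=\limsup\ell(i)$.

If $\ell^*=\infty$, choose a large $i$ such that $\ell(i)\ge5$ and $\ell(i)$ exceeds all earlier values. Then $x[0,i)$ ends with $g$, and Lemma 8(a) gives $x[0,i)r\in L$.

If $\ell^*<\infty$, there are arbitrarily large $i$ such that $\ell(i)=\ell^*$ and $x[0,i)$ ends with $g$. In Case III this follows from Lemma 6(a) when $\ell^*\ge5$, and from our renaming when $\ell^*=4$. Suppose $x[0,i)r\notin L$. By Lemma 8(a), $i-p$ lies in the finite set $\{j:\ell(j)>\ell^*\}$. By Lemma 8(c), $\ell(i-p)\ge i-2(i-p)$. These are incompatible for large $i$.

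So the required continuation exists. In Case III, the switching argument of Lemma 7 lets us take its tail in $Y$. Lemma 13, applied with the empty word as the tame word, then extends $u$ to a word of $U_m$. By (8) and (9), $\varphi(u)>0$. The same argument gives $\varphi(\tilde v)>0$.

Reversal gives $\varphi_{1,v}(\varnothing)=\varphi(\tilde v)$. Hence, by Proposition 15,
$$\varphi_{1,v}(u)=\frac{\varphi(u)\,\varphi(\tilde v)}{\varphi(\varnothing)}>0 .$$
We may extend $u$ and $v$ along their infinite continuations so that both have length $K$, with $K$ as large as §2 requires. By (5), $\alpha^{-n}N_n(u,v)$ converges. Its limit is the positive number above, so $N_n(u,v)>0$ for all large $n$. ∎
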